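\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definitions}[para]{Definitions}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{para}
\newtheorem{claim}[equation]{}

\newcommand\MM{{\mathfrak M}}
\newcommand\FF{{\mathbb F}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\HH{{\mathbb H}}
\newcommand\Vst{V_{\rm st}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\inter}{int}

\begin{document}

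\title[Volume and the cohomology ring]{Volume and the Cohomology Ring for Hyperbolic $3$-Manifolds and $3$-Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much hyperbolic volume is forced by a cohomology ring. Let $\MM$ be a closed, orientable, hyperbolic $3$-orbifold. We show that $\vol\MM$ is bounded below by a constant times the computational complexity of the triple cup product of the underlying manifold $|\MM|$, over any prime field. In characteristic other than $2$ and $3$ this is sharp for every ring: up to a universal constant if classes with zero products may be added, and up to a logarithmic factor otherwise. For every prime $p$, almost every mod $p$ cohomology ring with $\dim H^1=n$ forces volume of order $n^3/\log n$, and this is sharp in the same sense. The least volume realizing the Cartan $3$-form of $\mathfrak{gl}_n$ is $n^{\omega+o(1)}$, where $\omega$ is the exponent of matrix multiplication.
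\end{abstract}

\maketitle

\section{Introduction}

The Margulis Lemma implies that the dimension of the first homology of a hyperbolic $3$-manifold or $3$-orbifold is at most a constant times its volume (see \cite{gelander} for the orbifold case). Much work has gone into making this precise. For orientable manifolds, Guzman and Shalen \cite{gs}, improving on Agol, Leininger and Margalit \cite{alm}, showed that $\dim H_1(M;\ZZ_p)<168.602\cdot\vol M$. For a closed, orientable orbifold $\MM$ of small volume, Shalen \cite{shalen}, \cite{monograph} obtained explicit bounds on the mod $2$ homology of the underlying manifold $|\MM|$, and deduced bounds for $\MM$ itself.

A linear bound is the most that the dimension of homology can give, since a hyperbolic $3$-manifold whose fundamental group maps onto a non-abelian free group has covers with linearly growing Betti numbers. The purpose of this paper is to find out how much volume is forced by the whole cohomology \emph{ring}. The answer is typically close to the cube of the dimension, and for an individual ring it is governed by a quantity from algebraic complexity theory.

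Let $\FF$ be a prime field, that is, $\QQ$ or $\ZZ_p$. By Poincar\'e duality, the ring $H^*(Y;\FF)$ of a closed, connected, oriented $3$-manifold $Y$ is determined by the trilinear form
$$\mu_Y(x,y,z)=\langle x\cup y\cup z,[Y]\rangle\qquad\text{on }H^1(Y;\FF).$$
Call a trilinear form $\mu$ \emph{admissible} if it is alternating, in the case $\FF\ne\ZZ_2$, or if it is symmetric and satisfies $\mu(x,x,y)=\mu(x,y,y)$, in the case $\FF=\ZZ_2$. By the work of Postnikov, Sullivan and Turaev \cite{postnikov}, \cite{sullivan}, \cite{turaev}, the forms $\mu_Y$ are exactly the admissible ones. We denote by $V(\mu)$ the infimum of the volumes of closed, oriented, hyperbolic $3$-manifolds $M$ with $\mu_M\cong\mu$. We define $\Vst(\mu)\le V(\mu)$ in the same way, but require only that $\mu_M\cong\mu\oplus0$, where $0$ is the zero form on a space of any dimension.

The \emph{complexity} $\kappa(\mu)$ is the least number of terms needed to write $\mu$ as a trilinear polynomial on the solution space of a system of linear equations, the terms of the equations being counted along with those of the polynomial. The \emph{special complexity} $\kappa^*(\mu)$ is defined in the same way, using only sums of $3\times3$ determinants, and also cubes if $\FF=\ZZ_2$. Precise definitions are given in \ref{presentations}. The following result combines Theorem \ref{lower}, Theorem \ref{upper} and Corollary \ref{equivalence}.

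\begin{thmA}
There is a constant $C$ such that the following assertions hold over every prime field $\FF$.
\begin{enumerate}
\item Every closed, oriented, hyperbolic $3$-orbifold $\MM$ satisfies $\kappa(\mu_{|\MM|})\le C\vol\MM$.
\item Every admissible form $\mu$ satisfies $\Vst(\mu)\le C\kappa^*(\mu)$ and $V(\mu)\le C\kappa^*(\mu)\log\kappa^*(\mu)$.
\item If $\FF\ne\ZZ_2,\ZZ_3$, then every admissible form $\mu$ satisfies
$$C^{-1}\kappa(\mu)\le\Vst(\mu)\le C\kappa(\mu)\qquad\text{and}\qquad V(\mu)\le C\kappa(\mu)\log\kappa(\mu).$$
\end{enumerate}
\end{thmA}

Assertion (1) needs no hypothesis on the singular set, on triangle subgroups, or on irreducibility. It contains a linear bound for $\dim H_1(|\MM|;\FF)$, and for most rings it gives far more. This is shown by the next result, which is proved as Theorem \ref{typical}.

\begin{thmB}
There are constants $C$ and $n_0$ with the following properties. Let $n\ge n_0$, let $p$ be a prime, and set $\beta=n^3\log p/\log(np)$.
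\begin{enumerate}
\item For all but a proportion $p^{-n^3/12}$ of the admissible forms $\mu$ on $\ZZ_p^n$, every closed, oriented, hyperbolic $3$-orbifold $\MM$ with $\mu_{|\MM|}\cong\mu\oplus0$ has volume at least $\beta/C$.
\item Every admissible form $\mu$ on $\ZZ_p^n$ satisfies $\Vst(\mu)\le C\beta$.
\end{enumerate}
The same holds over $\QQ$ with $\beta=n^3$, the exceptions in (1) being contained in a proper algebraic subset.
\end{thmB}

Thus, apart from a vanishing proportion of the possible mod $2$ cohomology rings, an orbifold of large volume $v$ satisfies $\dim H_1(|\MM|;\ZZ_2)=O((v\log v)^{1/3})$, and the exponent $1/3$ cannot be lowered.

Some central quantities of complexity theory turn out to be volumes. Let $\rank\tau$ denote the tensor rank of a trilinear form $\tau$, and let $\omega$ denote the exponent of matrix multiplication over $\FF$ (see \ref{forms} and \ref{omega}). The following result, which holds in every characteristic, combines Proposition \ref{tensor rank} and Theorem \ref{cartan}.

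\begin{thmC}\leavevmode
\begin{enumerate}
\item For every non-zero trilinear form $\tau$, the infimum of the volumes of closed, oriented, hyperbolic $3$-manifolds $M$ such that $\tau$ is a restriction of $\mu_M$ lies between two universal positive multiples of $\rank\tau$.
\item Let $\gamma_n(A,B,D)=\tr(A(BD-DB))$ be the Cartan form on the space of $n\times n$ matrices over $\FF$. Then $\lim_{n\to\infty}\log V(\gamma_n)/\log n=\omega$.
\end{enumerate}
\end{thmC}

Cup products have been used in volume estimates by Culler, DeBlois and Shalen \cite{cds}, \cite{ds}, in the opposite direction: there a cup product of \emph{small} rank produces covers with large homology, and the conclusions are numerical. We know of no earlier lower bound for volume in terms of the cohomology ring that is superlinear in $\dim H^1$.

It should be said what is not proved here. The constants are not estimated, so the results add nothing to the numerical bounds of \cite{shalen} for small volume. We do not know whether the logarithm in Theorem A is needed. Nor do we know whether $\kappa$ and $\kappa^*$ are comparable over $\ZZ_2$ and $\ZZ_3$; this does not affect Theorems B and C.

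After the preliminaries of Section \ref{prelim}, the lower bound for volume is proved in Section \ref{lower section}. As in the theorem of J\o rgensen and Thurston (see \cite{kr}), the complement of certain tubes is modeled on a complex of size linear in the volume. The tubes may require arbitrarily many simplices. The point is that the interior of each tube contributes just one monomial to the cup product.

The converse occupies Sections \ref{links section} and \ref{surgery section}. Linear equations are imposed on cohomology by surgery, and their coefficients are stored in Dehn filling slopes, which cost only bounded volume. The manifold is then made hyperbolic by surgery on a link of small unknotted rings. Building a hyperbolic link from a fixed tangle in each piece of a decomposition goes back to Myers \cite{myers}, and a version using tetrahedra appears in \cite{lw}. The idea of turning sparse matrices into manifolds of comparable size is used, in high dimensions, in \cite{fh}. Theorems B and C are deduced in Section \ref{bounds section}, using the counting method of Shannon and the table method of Lupanov (see \cite{jukna}).

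\section{Conventions and Preliminaries}\label{prelim}

\begin{para}
Throughout, $\FF$ is a prime field, vector spaces are finite-dimensional over $\FF$, and homology and cohomology have coefficients in $\FF$ unless others are indicated. Constants implied by the symbol $O(\cdot)$ are absolute, and in particular independent of $\FF$, unless a dependence is shown by a subscript. Hyperbolic manifolds and orbifolds are connected.
\end{para}

\begin{para}\label{forms}
Let $\tau:U_1\times U_2\times U_3\to\FF$ be trilinear. Its \emph{rank} is the least number of products $a\otimes b\otimes c$ of linear forms whose sum is $\tau$. A \emph{restriction} of $\tau$ is a form obtained by composing $\tau$ with a linear map in each of the three arguments. Restriction does not increase rank.

If $\tau$ is a trilinear form on a single space $W$, then $\Alt\tau$ denotes the signed sum of the six forms obtained by permuting its arguments. We write $a\wedge b\wedge c=\Alt(a\otimes b\otimes c)$ and $a^3=a\otimes a\otimes a$. An \emph{elementary form} is a form $a\wedge b\wedge c$ or, if $\FF=\ZZ_2$, a form $a^3$. Every alternating form is a sum of forms $a\wedge b\wedge c$. If $\FF=\ZZ_2$ and $\mu$ is admissible, and if $(e_i)$ and $(x_i)$ are dual bases, then
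\begin{equation}\label{cubes}
\mu+\sum_i\mu(e_i,e_i,e_i)\,x_i^3+\sum_{i<j}\mu(e_i,e_i,e_j)\big((x_i+x_j)^3+x_i^3+x_j^3\big)
\end{equation}
is symmetric and vanishes on every triple of basis vectors with a repetition, and is therefore alternating. Hence every admissible form is a sum of elementary forms.

An admissible form $\mu$ on $W$ is the direct sum of a zero form and the form that it induces on $W/\{w:\mu(w,\cdot,\cdot)=0\}$. Hence $\dim W$ and the isomorphism class of $\mu\oplus0$ determine the isomorphism class of $\mu$.
\end{para}

\begin{definitions}\label{presentations}
A \emph{presentation} of an admissible form $\mu$ on $W$ consists of
\begin{itemize}
\item a system of homogeneous linear equations in variables $x_1,\dots,x_m$, with solution space $Z\subset\FF^m$,
\item a trilinear form $P$ on $\FF^m$, and
\item a surjective linear map $\pi:Z\to W$,
\end{itemize}
such that $\mu(\pi u,\pi v,\pi w)=P(u,v,w)$ for all $u,v,w\in Z$. Its \emph{size} is the sum of $m$, the number of non-zero coefficients in the equations, and the number of non-zero coefficients of $P$.

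A \emph{special presentation} is one in which $P$ is given as a sum of elementary forms $x_i\wedge x_j\wedge x_k$ or $x_i^3$ in the coordinate functions. In computing its size we count $6$ for each of these summands, in place of the coefficients of $P$.

We define $\kappa(\mu)$ and $\kappa^*(\mu)$ to be the least integer $s\ge2$ such that $\mu$ has a presentation, or respectively a special presentation, of size at most $s$.
\end{definitions}

\begin{lemma}\label{basic}
Let $\mu$ be an admissible form on $W$.
\begin{enumerate}
\item We have $\max(\dim W,\rank\mu)\le\kappa(\mu)\le\kappa^*(\mu)$, and $\kappa(\mu)\le\kappa(\mu\oplus0)$.
\item In any presentation, special or not, we may arrange that $\pi$ is bijective by at most doubling the size.
\item If $\FF\ne\ZZ_2,\ZZ_3$, then $\kappa^*(\mu)\le9\kappa(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A linear section of $\pi$ exhibits $\mu$ as a restriction of $P$. A presentation of $\mu\oplus0$ becomes one of $\mu$ when $\pi$ is composed with a projection. Assertion (1) follows.

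For (2), choose coordinate functions whose restrictions form a basis of the dual of $\ker\pi$, and add equations setting them equal to $0$.

For (3), note that $\Alt P=6P$ on $Z$. For each monomial $a\,x_i\otimes x_j\otimes x_k$ of $P$, introduce a new variable $x$ and the equation $6x=ax_i$, and replace the monomial by $x\wedge x_j\wedge x_k$.
\end{proof}

\begin{para}\label{programs}
Presentations arise from computations as follows. Consider a list of non-zero linear forms on $\FF^n$ which begins with the coordinate functions, and in which each later term is given as a linear combination of earlier ones. Suppose that $\ell$ non-zero coefficients are used in all, and that $\mu$ is a sum of $e$ elementary forms in the terms of the list. Taking one variable for each term of the list, and one equation for each later term, we obtain $\kappa^*(\mu)=O(n+\ell+e)$.
\end{para}

\begin{para}\label{thurston}
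We will use three theorems of Thurston \cite{notes}, \cite{bulletin}. Let $E$ be a compact, connected, orientable $3$-manifold whose boundary is a non-empty union of tori.
\begin{enumerate}[(a)]
\item If $E$ is irreducible and not Seifert fibered, and every subgroup of $\pi_1(E)$ isomorphic to $\ZZ^2$ is peripheral, then $\inter E$ is hyperbolic, with finite volume.
\item If $\inter E$ is hyperbolic with finite volume, and $E$ has a triangulation with $t$ tetrahedra, then $\vol(\inter E)\le v_3t$, where $v_3$ is the volume of a regular ideal tetrahedron.
\item If $\inter E$ is hyperbolic with finite volume, then every Dehn filling of $E$ whose slopes avoid a certain finite set on each boundary torus is hyperbolic, with smaller volume.
\end{enumerate}
\end{para}

\section{Cup products in the underlying manifold of an orbifold}\label{lower section}

In this section $\MM=\HH^3/\Gamma$ is a closed, oriented, hyperbolic $3$-orbifold, and $Y=|\MM|$ has the quotient metric.

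\begin{para}\label{tubes}
By the Margulis Lemma there is a universal constant $\varepsilon>0$ such that, for every $x\in\HH^3$, the elements of $\Gamma$ that move $x$ by at most $20\varepsilon$ generate an elementary group. Since $\Gamma$ has no parabolics, an elementary subgroup either preserves a geodesic line or is isomorphic to $A_4$, $S_4$ or $A_5$.

Say that an element of $\Gamma$ has \emph{high order} if its order is infinite or greater than $6$. Two elements of high order in an elementary subgroup have the same axis. For a geodesic line $A$ and $r>0$, let $T_A(r)$ be the set of points that are moved by less than $r$ by some element of high order with axis $A$. This set is either empty or an open tube about $A$. The sets $T_A(20\varepsilon)$ are pairwise disjoint.

Let $X\subset Y$ be the complement of the image of $\bigcup_AT_A(10\varepsilon)$. It is a non-empty compact $3$-manifold. The closure $J$ of each component of $Y-X$ is the image of a closed tube $\overline{T_A(10\varepsilon)}$, and is a solid torus or a ball. We denote by $J^+$ the image of $T_A(20\varepsilon)$. The sets $J^+$ are disjoint, and $J^+$ contains the open $5\varepsilon$-neighborhood of $J$. Since $J^+$ deformation retracts to a circle or an arc, we have $\dim H^1(J^+)\le1$.

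Note that $X$ may meet the singular set of $\MM$.
\end{para}

\begin{lemma}\label{local}
Let $x$ be a point of $X$.
\begin{enumerate}
\item The ball of radius $\varepsilon/2$ about $x$ has volume at least $v_0$, where $v_0>0$ is universal.
\item Every loop in the open ball of radius $5\varepsilon$ about $x$ is null-homotopic in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde x\in\HH^3$ lie over $x$. Every element of $\Gamma$ that moves $\tilde x$ by less than $10\varepsilon$ has order at most $6$.

The elements that move $\tilde x$ by less than $\varepsilon$ lie in an elementary group. That group has a subgroup $\Gamma_0$ of index at most $60$ which fixes both ends of some line. If two of these elements lie in the same left coset of $\Gamma_0$, they differ by an element of $\Gamma_0$ that moves $\tilde x$ by less than $2\varepsilon$, and hence by one of the $12$ rotations of order at most $6$ about the line. So there are at most $720$ of them, and the projection to $Y$ is at most $720$-to-one on the ball of radius $\varepsilon/2$ about $\tilde x$. This proves (1).

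By subdividing a loop in the ball of radius $5\varepsilon$, and joining the points of subdivision to $x$ by shortest paths, we write it as a product of loops that lift to paths from $\tilde x$ to points $\gamma\tilde x$ with $d(\tilde x,\gamma\tilde x)<10\varepsilon$. Each such $\gamma$ fixes a point $z$. The lifted path is homotopic to $[\tilde x,z]\cup[z,\gamma\tilde x]$, which projects to a path followed by its inverse. This proves (2).
\end{proof}

\begin{theorem}\label{lower}
We have $\kappa(\mu_{|\MM|})=O(\vol\MM)$.
\end{theorem}

\begin{proof}
Choose a maximal subset $S$ of $X$ whose points are at mutual distances at least $\varepsilon$. Let $R$ be the simplicial complex whose simplices are the subsets of $S$ of diameter at most $3\varepsilon$. By Lemma \ref{local}(1), the set $S$ has at most $\vol\MM/v_0$ points, and each vertex of $R$ has $O(1)$ neighbors. Hence $R$ has $O(\vol\MM)$ simplices.

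Triangulate $Y$ by simplices of diameter less than $\varepsilon/2$, with $X$ as a subcomplex. No bound on the size of this triangulation will be needed. Sending each vertex of $X$ to a nearest point of $S$ defines a simplicial map $\rho:X\to R$. Order the vertices of $R$, and order those of $Y$ so that $\rho$ is weakly increasing. Then $\rho^*$ commutes with the cup product of simplicial cochains.

Map each edge of $R$ to a shortest path in $Y$ between its endpoints. By Lemma \ref{local}(2), this extends to a map $\sigma$ from the $2$-skeleton of $R$ to $Y$. By the same assertion, $\sigma\circ\rho$ is homotopic to the inclusion on the $1$-skeleton of $X$. Thus we have a map $\sigma^*:H^1(Y)\to H^1(R)$ such that
\begin{equation}\label{section}
\rho^*\sigma^*\xi=\xi|X\qquad\text{for every }\xi\in H^1(Y).
\end{equation}

For each $J$, let $R_J$ be the subcomplex $\rho(\partial J)$ of $R$. The map $\sigma$ carries the $1$-skeleton of $R_J$ into $J^+$. Hence the $R_J$ are disjoint, and the class $(\sigma^*\xi)|R_J$ depends only on $\xi|J^+$. These classes therefore form a subspace of $H^1(R_J)$ of dimension at most $1$. Choose a cocycle $\theta_J$ on $R_J$ whose class spans this subspace. By (\ref{section}), the class of the cocycle $\rho^*\theta_J$ on $\partial J$ is the restriction of a class on $Y$. Hence $\rho^*\theta_J$ extends to a cocycle $\tilde\theta_J$ on $J$, which we fix.

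Let $Z$ be the space of all systems $z=(u,(t_J),(f_J))$, where $u$ is a $1$-cochain on $R$, each $t_J$ is a scalar, each $f_J$ is a $0$-cochain on $R_J$, and
$$\delta u=0,\qquad u|R_J=t_J\theta_J+\delta f_J\quad\text{for every }J.$$
The numbers of variables and of non-zero coefficients in these equations are $O(\vol\MM)$.

Given $z\in Z$, let $\tilde f_J$ be the extension by zero of $\rho^*f_J$ from $\partial J$ to $J$. Define a cocycle $\tilde u$ on $Y$ by
$$\tilde u|X=\rho^*u,\qquad\tilde u|J=t_J\tilde\theta_J+\delta\tilde f_J,$$
and let $\pi(z)\in H^1(Y)$ be its class. The map $\pi$ is linear. To see that it is surjective, let $\xi\in H^1(Y)$ be given. By the choice of the $\theta_J$, a cocycle $u$ representing $\sigma^*\xi$ can be completed to an element $z$ of $Z$. By (\ref{section}), the classes $\pi(z)$ and $\xi$ agree on $X$. Since $Y$ is obtained from $X$ by attaching cells of dimensions $2$ and $3$, they are equal.

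It remains to express the cup product. Let $z,z',z''\in Z$ be given. Fix $J$, and omit it from the subscripts. On $J$ we have the identity of cochains
\begin{align*}
\tilde u\cup\tilde u'\cup\tilde u''-tt't''\,\tilde\theta\cup\tilde\theta\cup\tilde\theta
&=\delta\tilde f\cup\tilde u'\cup\tilde u''+t\,\tilde\theta\cup\delta\tilde f'\cup\tilde u''+tt'\,\tilde\theta\cup\tilde\theta\cup\delta\tilde f''\\
&=\delta\big(\tilde f\cup\tilde u'\cup\tilde u''-t\,\tilde\theta\cup\tilde f'\cup\tilde u''+tt'\,\tilde\theta\cup\tilde\theta\cup\tilde f''\big).
\end{align*}
On $\partial J$, the cochain in parentheses is the pull-back under $\rho$ of the $2$-cochain
$$b_J=f\cup u'\cup u''-t\,\theta\cup f'\cup u''+tt'\,\theta\cup\theta\cup f''$$
on $R_J$. Set $c_J=\langle\tilde\theta_J\cup\tilde\theta_J\cup\tilde\theta_J,[J]\rangle\in\FF$. Then
$$\mu_Y(\pi z,\pi z',\pi z'')=\langle u\cup u'\cup u'',\rho_\#[X]\rangle+\sum_J\Big(c_Jt_Jt_J't_J''+\langle b_J,\rho_\#[\partial J]\rangle\Big).$$
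The right hand side is a trilinear polynomial in the coordinates of $z$, $z'$ and $z''$. It has at most one monomial for each $3$-simplex of $R$, one for each $J$, and three for each $2$-simplex of each $R_J$. We have therefore obtained a presentation of $\mu_Y$ of size $O(\vol\MM)$.
\end{proof}

\section{Hyperbolic links of linear volume}\label{links section}

\begin{proposition}\label{rings}
Let $X$ be a compact, connected, orientable $3$-manifold whose boundary is a possibly empty union of tori, and suppose that $X$ has a triangulation with $t$ tetrahedra. Then there is a non-empty link $L\subset\inter X$, each component of which bounds a disk in $\inter X$, such that $(\inter X)-L$ is hyperbolic with volume $O(t)$.
\end{proposition}

\begin{proof}
Attach a cone to each component of $\partial X$, and let $K$ be the barycentric subdivision of the resulting complex. It has $O(t)$ tetrahedra. The link of each vertex is a flag triangulation of a sphere or a torus; the vertices with torus links will be called \emph{cone points}. Each edge lies in at least four tetrahedra.

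By a \emph{chamber} we mean a tetrahedron $v_0v_1v_2v_3$ of the barycentric subdivision of $K$, where $v_i$ is the barycenter of an $i$-simplex. Name its faces
$$a=v_0v_1v_2,\qquad b=v_0v_1v_3,\qquad c=v_0v_2v_3,\qquad d=v_1v_2v_3.$$
In $a$, draw a segment $\alpha$ from an interior point of $v_0v_2$ to an interior point of $v_1v_2$. In $d$, draw a segment $\alpha'$ from an interior point of $v_1v_3$ to an interior point of $v_1v_2$. Do this in the same way in every chamber, and so that on $v_1v_2$ the endpoint of $\alpha$ is nearer to $v_1$ than the endpoint of $\alpha'$. The segments $\alpha$ form one circle in each triangle of $K$, and the segments $\alpha'$ form one circle in the $2$-cell dual to each edge of $K$. These circles are disjoint, and each bounds a disk that misses the cone points. Let $L$ be their union.

Let $W\cong(\inter X)-L$ be the complement in $K$ of $L$ and the cone points. It is the interior of a compact manifold having a triangulation with $O(t)$ tetrahedra. In view of \ref{thurston}(b), it is enough to verify the hypotheses of \ref{thurston}(a).

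The segment $\alpha$ divides $a$ into faces $a_1\ni v_2$ and $a_2$, and $\alpha'$ divides $d$ into faces $d_1\ni v_1$ and $d_2$. If we regard the four endpoints of $\alpha$ and $\alpha'$ as vertices, the chamber becomes a combinatorial cube, whose pairs of opposite faces are
$$\{a_1,b\},\qquad\{a_2,d_2\},\qquad\{d_1,c\}.$$
Assign the dihedral angle $\pi/4$ to $v_0v_1=a_2\cap b$, the angle $\pi/3$ to $v_0v_3=b\cap c$ and to $v_2v_3=c\cap d_2$, and the angle $\pi/2$ to the other nine edges. The sum of the angles at each vertex exceeds $\pi$. Each of the three families of four parallel edges contains one of the three edges just named, and so has angle sum less than $2\pi$. For a cube these are the hypotheses of Andreev's Theorem \cite{rhd}. Hence there is a compact hyperbolic cube with these angles. We give every chamber its metric.

Let $\widetilde W$ be the universal cover of $W$, and let $\Omega$ be its metric completion. Then $\Omega$ is a complex made of copies of the cube. It is obtained from $\widetilde W$ by adding a set $\Sigma$, which consists of isolated points lying over the cone points and of a $1$-manifold lying over $L$. Since loops in $\Omega$ can be pushed off $\Sigma$, the space $\Omega$ is simply connected. We claim:

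\begin{claim}\label{cat}
$\Omega$ is a ${\rm CAT}(-1)$ space.
\end{claim}

By the link condition \cite[II.5.2 and II.5.4]{bh}, it suffices to show that the link of each vertex of $\Omega$ is ${\rm CAT}(1)$. At $v_3$ and $v_2$ the link is the unit sphere, tiled by $24$ and $12$ triangles respectively. At $v_1$ it is the spherical suspension of a circle of length $k\pi/2$, where $k\ge4$ is the number of tetrahedra around the corresponding edge of $K$.

At $v_0$ each chamber contributes a spherical triangle with angles $\pi/4$, $\pi/3$ and $\pi/2$. The six such triangles in one tetrahedron of $K$ make up a triangle with three right angles. Thus the link is a covering of a flag complex, with the all-right metric. It is itself a flag complex, and is ${\rm CAT}(1)$ by Gromov's criterion \cite[II.5.18]{bh}.

Finally, near a point of $L$ the metric of $K$ is that of a hyperbolic cone manifold with cone angle $\pi$. Each component of $L$ is null-homologous in $X$, so that its meridian has infinite order in $H_1(W;\ZZ)$. Hence the link of a vertex lying over $L$ is the spherical suspension of $\RR$, which is ${\rm CAT}(1)$. This proves \ref{cat}. It also shows that the components of $\Sigma$ lying over $L$ are geodesic lines.

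We next show that $W$ is irreducible. Each line in $\Sigma$ has a regular neighborhood which remains contractible when the line is removed. Hence $\widetilde W$ is homotopy equivalent to the complement in $\Omega$ of the isolated points of $\Sigma$. Since $\Omega$ is contractible, excision gives
$$H_i(\widetilde W;\ZZ)\cong\bigoplus_FH_i(F;\ZZ)\qquad(i\ge1),$$
where $F$ ranges over the links of these isolated points. Each $F$ is a connected covering of a torus. Taking $i=1$, we see that each $F$ is a plane. Taking $i=2$, we then see that $\pi_2(W)=0$. By the Poincar\'e Conjecture, proved by Perelman, $W$ is irreducible.

The group $\pi_1(W)$ acts on $\Omega$ by cellular isometries, and acts freely and properly discontinuously on $\widetilde W$. Since $\Omega$ has finitely many isometry types of cells, each non-trivial element either has a fixed point or translates an axis \cite{bridson}. In the first case its fixed set is convex, and so lies in a single component of $\Sigma$. In the second case the axis is unique by \ref{cat}. The stabilizers of the components of $\Sigma$ are the peripheral subgroups.

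Let $G<\pi_1(W)$ be isomorphic to $\ZZ^2$. If a non-trivial element of $G$ has a fixed point, then $G$ preserves the component of $\Sigma$ that contains its fixed set, and is peripheral. Otherwise $G$ preserves an axis, and acts on it freely by translations, hence with dense orbits. By proper discontinuity the axis misses $\widetilde W$. It is therefore a component of $\Sigma$, and again $G$ is peripheral.

If $W$ were Seifert fibered, a regular fiber would define a non-trivial element $g$ lying in every peripheral subgroup, and hence preserving two distinct lines of $\Sigma$. If $g$ had a fixed point, it would fix the nearest point of each line. If not, both lines would be axes of $g$. We have seen that each of these conclusions is impossible. Thus the hypotheses of \ref{thurston}(a) hold.
\end{proof}

\section{Surgery and linear equations}\label{surgery section}

We begin with two lemmas about the effect of surgery on cup products. In both, $N$ is a closed, connected, oriented $3$-manifold.

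\begin{lemma}\label{impose}
Let $\Lambda\subset N$ be an oriented link whose components represent linearly independent elements of $H_1(N)$, and let $A\subset H^1(N)$ be the annihilator of these elements. If $N'$ is obtained by any integral surgery on $\Lambda$, then $\mu_{N'}\cong\mu_N|A$.
\end{lemma}

\begin{proof}
Let $Q$ be the trace of the surgery, obtained by attaching $2$-handles to $N\times[0,1]$. Restriction identifies $H^1(Q)$ with $A$. We may also obtain $Q$ from $N'\times[0,1]$ by attaching $2$-handles along the meridians of $\Lambda$. By independence and Poincar\'e duality, each component of $\Lambda$ has intersection number $1$ with some $2$-cycle that has intersection number $0$ with the other components. Hence the meridians vanish in $H_1(N-\Lambda)$, and therefore in $H_1(N')$. It follows that $H^1(Q)\to H^1(N')$ is an isomorphism. Since $[N]$ and $[N']$ are homologous in $Q$, the triple products agree.
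\end{proof}

\begin{lemma}\label{harmless}
Let $L\subset N$ be a link each of whose components bounds a disk, and let $m_i$ and $l_i$ be the meridians and the longitudes defined by these disks. Let $k\ge2$ be an integer, divisible by $p$ if $\FF=\ZZ_p$. If $M$ is obtained by surgery on $L$ along the slopes $m_i+kl_i$, then $\mu_M\cong\mu_N$.
\end{lemma}

\begin{proof}
Let $E$ be the exterior of $L$. In $H_1(E;\ZZ)$ we have $l_i=\sum_ja_{ij}m_j$ for some integer matrix $(a_{ij})$. The determinant of $I+k(a_{ij})$ is congruent to $1$ modulo $k$, and is therefore non-zero in $\FF$. Hence a class in $H^1(E)$ vanishes on all the $m_i+kl_i$ if and only if it vanishes on all the $m_i$, and in that case it vanishes on $\partial E$. Thus $H^1(M)$ and $H^1(N)$ restrict isomorphically to the same subspace of $H^1(E)$, and every class in that subspace comes from $H^1(E,\partial E)$. Both triple products are obtained by multiplying such relative classes and evaluating on $[E,\partial E]$.
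\end{proof}

The next lemma is the source of the logarithm in Theorem A. It is close to the three-page book embeddings of Enomoto and Miyauchi \cite{em}.

\begin{lemma}\label{shuffle}
Let $\phi$ be a permutation of $\{1,\dots,t\}$, where $t\ge2$. Then $S^3$ has a triangulation with $O(t\log t)$ tetrahedra, containing an oriented link $\Lambda_0$ and an arc $\lambda$ as subcomplexes, such that:
\begin{enumerate}
\item $\lambda\cap\Lambda_0$ consists of points $q_1,\dots,q_t$, in this order along $\lambda$;
\item the next of these points after $q_i$ along $\Lambda_0$ is $q_{\phi(i)}$; and
\item each subarc $[q_i,q_{i+1}]$ of $\lambda$ meets $O(1)$ simplices.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a permutation a \emph{shuffle} if $\{1,\dots,t\}$ can be partitioned into two sets on each of which it is increasing. Sorting by binary digits, beginning with the last, writes $\phi$ as a product $\phi_r\cdots\phi_1$ of shuffles, where $3\le r=O(\log t)$.

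In $S^2\subset S^3$ draw $r$ meridians $\lambda_0,\dots,\lambda_{r-1}$ from pole to pole, in cyclic order, and set $\lambda=\lambda_r=\lambda_0$. Mark $t$ interior points on each of them. Replace the lune between $\lambda_{j-1}$ and $\lambda_j$ by a thin ball, bounded by an upper and a lower disk with common boundary $\lambda_{j-1}\cup\lambda_j$. For each $i$, join the $i$-th point of $\lambda_{j-1}$ to the $\phi_j(i)$-th point of $\lambda_j$ by an arc. Use the upper disk for one set of the partition belonging to $\phi_j$, and the lower disk for the other. The arcs can then be taken to be disjoint. Their union, over all $j$, is a link $\Lambda_0$ satisfying (1) and (2).

The arcs and meridians divide the disks into $O(rt)$ polygons. These polygons, the $r$ thin balls and the two complementary balls define a regular cell structure on $S^3$. It has $O(rt)$ edges. Each edge, and each marked point, is incident to $O(1)$ cells. The barycentric subdivision is the required triangulation.
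\end{proof}

\begin{para}\label{blocks}
By a \emph{block} we mean one of the following closed, oriented $3$-manifolds $B$, together with certain \emph{distinguished classes} in $H_1(B)$. We regard these classes as linear forms on $H^1(B)$.
\begin{itemize}
\item A \emph{variable block} is $S^2\times S^1$, with the class $x$ of the circle factor. Here $\mu_B=0$.
\item A \emph{multiplier block} is associated to a rational number $r=a/b$, in lowest terms, with $b\ne0$ in $\FF$. It is obtained from $T^2\times[0,1]$, where $H_1(T^2;\ZZ)$ has basis $x,y$, by filling both boundary tori along the slope $ax-by$. It is homeomorphic to $S^2\times S^1$, so that $\mu_B=0$. The distinguished classes are $x$, which spans $H_1(B)$, and $y=rx$.
\item A \emph{product block} is $T^3$, with the classes $x,y,z$ of its factors, or, if $\FF=\ZZ_2$, the manifold $\RR P^3$, with its non-zero class $x$. Here $\mu_B=x\wedge y\wedge z$ or $\mu_B=x^3$ respectively.
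\end{itemize}
\end{para}

\begin{theorem}\label{upper}
Let $\mu$ be an admissible form, and set $s=\kappa^*(\mu)$. Then $\Vst(\mu)=O(s)$ and $V(\mu)=O(s\log s)$.
\end{theorem}

\begin{proof}
By Lemma \ref{basic}(2), there is a special presentation of $\mu$, of size at most $2s$, in which $\pi$ is bijective. We first translate it into a collection of blocks and a collection of \emph{relations}, by which we mean sums of distinguished classes with coefficients $\pm1$. The multiplier blocks will depend on a positive integer $k$.

Take a variable block for each variable $x_i$, and denote its class by $x_i$ as well. For each elementary summand of $P$ take a product block, with relations equating its distinguished classes to the appropriate $x_i$. For each non-zero term $cx_i$ of an equation take two multiplier blocks, with classes $x,y$ and $x',y'$, and with ratios
$$r=k,\quad r'=c/k\quad\text{if }\FF=\QQ;\qquad r=1+pk,\quad r'=\tilde c+pk\quad\text{if }\FF=\ZZ_p.$$
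Here $\tilde c$ is a fixed integer representing $c$. Add the relations $x-x_i$ and $x'-y$, which together force $y'=cx_i$. For each equation add the relation that is the sum of the classes $y'$ belonging to its terms.

Now use further variable blocks to record the partial sums of long relations, and to replace any frequently occurring variable by a chain of equal copies. This gives:

\begin{claim}\label{system}
There are $O(s)$ blocks. Each relation has at most three terms, and each distinguished class occurs at most three times. The restriction of $\bigoplus_B\mu_B$ to the annihilator of the relations in $\bigoplus_BH^1(B)$ is isomorphic to $\mu$.
\end{claim}

After restricting $k$ to an infinite set, and discarding a fixed set of redundant relations, we may assume that the relations are linearly independent in $\bigoplus_BH_1(B)$.

In each block choose disjoint oriented knots, one for each occurrence of one of its distinguished classes in a relation, representing that class with the sign of the occurrence. In a multiplier block take them to lie in $T^2\times[0,1]$. By \ref{system}, these choices can be made from a fixed finite list. Thus the blocks, with the filling solid tori of the multiplier blocks removed, have triangulations of bounded size, independent of $k$, in which the knots are subcomplexes.

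We will assemble the blocks into a closed, connected, oriented manifold $N_k$ containing a link $\Lambda$ whose components represent the relations. We do this in two ways.

\emph{First assembly.} For each relation, form the connected sum of the knots belonging to its terms. That is, to join two knots, remove a small ball centered on each, and glue the two boundary spheres so as to match the orientations of the manifolds and of the knots. If the resulting manifold is disconnected, join its components in a chain by ordinary connected sums. Then $N_k$ is the connected sum of the blocks and of some additional copies of $S^2\times S^1$. Each component of $\Lambda$ is homologous to the sum of the knots from which it was formed, and so has no component in the homology of the additional summands. By \ref{system}, the restriction of $\mu_{N_k}$ to the annihilator of $\Lambda$ is isomorphic to $\mu\oplus0$. Since $O(1)$ balls are removed from each block, the triangulations fit together to give one with $O(s)$ tetrahedra.

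\emph{Second assembly.} Let $t=O(s)$ be the total number of knots. If $t\le1$ we simply take the connected sum of the blocks. Otherwise, number the knots so that those in any one block are consecutive. Let $\phi$ be a permutation whose cycles are the sets of knots belonging to the various relations, and apply Lemma \ref{shuffle}.

For a block containing the knots numbered $i,\dots,j$, take a regular neighborhood of $[q_i,q_j]\subset\lambda$. This is a ball in $S^3$ which meets $\Lambda_0$ in one arc through each of $q_i,\dots,q_j$. In the block, take a ball which meets each knot in one arc. Remove the interiors of both balls, and glue their boundaries, respecting orientations, so that the remainder of the $h$-th knot replaces the arc through $q_h$ for $i\le h\le j$. Attach the blocks without knots by ordinary connected sums.

Now $N_k$ is the connected sum of the blocks alone, and the components of the resulting link $\Lambda$ represent the relations. By \ref{system}, the restriction of $\mu_{N_k}$ to the annihilator of $\Lambda$ is isomorphic to $\mu$. By Lemma \ref{shuffle}(3), the marked spheres being glued have triangulations of bounded size, so that each gluing can be effected by one of finitely many triangulated collars. We obtain a triangulation with $O(s\log s)$ tetrahedra.

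In either case, let $X$ be obtained from $N_k$ by removing the interiors of the filling solid tori of the multiplier blocks and of a regular neighborhood of $\Lambda$. Then $X$ does not depend on $k$, and it has a triangulation with $O(s)$ or $O(s\log s)$ tetrahedra respectively. Let $L\subset X$ be the link given by Proposition \ref{rings}, and let $E$ be its exterior in $X$. Define a closed manifold $M_k$ by filling the boundary tori of $E$ as follows.
\begin{itemize}
\item Fill the tori of the multiplier blocks as in $N_k$.
\item Fill the tori around $\Lambda$ along $l+km$, where $m$ is the meridian and $l$ is a fixed longitude.
\item Fill the tori around $L$ along $m_i+k'l_i$, where $k'=k$ if $\FF=\QQ$ and $k'=pk$ if $\FF=\ZZ_p$.
\end{itemize}
For $k\ge2$, Lemmas \ref{impose} and \ref{harmless} show that $\mu_{M_k}$ is isomorphic to $\mu\oplus0$ in the first case and to $\mu$ in the second. On each boundary torus of $E$, distinct values of $k$ give distinct slopes. Hence by \ref{thurston}(c), for large $k$ the manifold $M_k$ is hyperbolic, with volume less than $\vol(\inter E)$. By Proposition \ref{rings}, the latter volume is $O(s)$ in the first case and $O(s\log s)$ in the second.
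\end{proof}

\section{Bounds for volume}\label{bounds section}

The following corollary completes the proof of Theorem A.

\begin{corollary}\label{equivalence}
For every admissible form $\mu$ we have $\kappa(\mu)=O(\Vst(\mu))$. If $\FF\ne\ZZ_2,\ZZ_3$, we also have $\Vst(\mu)=O(\kappa(\mu))$ and $V(\mu)=O(\kappa(\mu)\log\kappa(\mu))$.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem \ref{lower} and Lemma \ref{basic}(1), and the second from Theorem \ref{upper} and Lemma \ref{basic}(3).
\end{proof}

The next result was stated in the introduction as Theorem B.

\begin{theorem}\label{typical}
There are absolute constants $C$ and $n_0$ with the following properties. Let $n\ge n_0$. Set $\beta=n^3\log p/\log(np)$ if $\FF=\ZZ_p$, and $\beta=n^3$ if $\FF=\QQ$.
\begin{enumerate}
\item For every admissible form $\mu$ on $\FF^n$ outside an exceptional set, every closed, oriented, hyperbolic $3$-orbifold $\MM$ with $\mu_{|\MM|}\cong\mu\oplus0$ has volume at least $\beta/C$. If $\FF=\ZZ_p$, the exceptional set has proportion at most $p^{-n^3/12}$. If $\FF=\QQ$, it lies in a proper algebraic subset of the space of alternating forms.
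\item Every admissible form $\mu$ on $\FF^n$ satisfies $\Vst(\mu)\le C\beta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Set $s=\lfloor\beta/200\rfloor$, and call $\mu$ exceptional if $\kappa(\mu)\le s$. For a form that is not exceptional, the volume bound in (1) follows from Theorem \ref{lower} and Lemma \ref{basic}(1). We must estimate the size of the exceptional set.

Suppose that $\FF=\ZZ_p$. By adding unused variables, we may regard a presentation of size at most $s$ as having exactly $s$ variables. There are then at most $(s^2p)^s$ possibilities for its equations and at most $(s^3p)^s$ for $P$. These data determine $P|Z\cong\mu\oplus0$, and hence, by \ref{forms}, they determine $\mu$ up to isomorphism. An isomorphism class contains at most $p^{n^2}$ forms. Since $s\le n^3$, the number of exceptional forms is at most
$$(s^5p^2)^s\,p^{n^2}\le(np)^{15s}\,p^{n^2}\le p^{3n^3/40+n^2}.$$
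There are at least $p^{\binom n3}$ admissible forms. As $\frac16-\frac3{40}>\frac1{12}$, the required estimate holds when $n$ exceeds an absolute constant.

Suppose that $\FF=\QQ$. By Lemma \ref{basic}(2), an exceptional form has a presentation of size at most $2s$ in which $\pi$ is bijective. There are finitely many possibilities for the number of variables, the positions of the non-zero coefficients, and the position of a maximal non-singular minor in the matrix of the equations. When these are fixed, Cramer's rule gives a basis of $Z$ depending rationally on the coefficients. Then $\mu$ is a rational function of at most $2s$ coefficients and of the $n^2$ entries of the matrix of $\pi$. For large $n$ we have $2s+n^2<\binom n3$, so that the exceptional forms lie in a finite union of proper subvarieties. This proves (1).

To prove (2) it suffices, by Theorem \ref{upper}, to show that $\kappa^*(\mu)=O(\beta)$. By (\ref{cubes}), apart from $O(n^2)$ cubes of the forms $x_i$ and $x_i+x_j$ when $\FF=\ZZ_2$, we may write
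$$\mu=\sum_{i<j}x_i\wedge x_j\wedge y_{ij}$$
for some linear forms $y_{ij}$. By \ref{programs} this gives $\kappa^*(\mu)=O(n^3)$, which is enough if $\FF=\QQ$ or $p>n$.

If $p\le n$, set $b=\lfloor\log n/\log p\rfloor$, so that $b\ge\log(np)/(3\log p)$. Divide the coordinates into $\lceil n/b\rceil$ groups of size at most $b$. First list all the non-zero linear forms that involve only one group. There are at most $n^2$ of these, each with at most $b$ coefficients. Each $y_{ij}$ is then a sum of at most $\lceil n/b\rceil$ forms from the list. By \ref{programs},
$$\kappa^*(\mu)=O(n^2b+n^3/b)=O(n^3/b)=O(\beta).\qedhere$$
\end{proof}

We conclude with the two assertions of Theorem C.

\begin{proposition}\label{tensor rank}
Let $\tau$ be a non-zero trilinear form. If $\tau$ is a restriction of $\mu_{|\MM|}$ for a closed, oriented, hyperbolic $3$-orbifold $\MM$, then $\rank\tau=O(\vol\MM)$. Conversely, $\tau$ is a restriction of $\mu_M$ for some closed, oriented, hyperbolic $3$-manifold $M$ of volume $O(\rank\tau)$.
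\end{proposition}

\begin{proof}
The first assertion follows from Theorem \ref{lower} and Lemma \ref{basic}(1). For the second, write $\tau=\sum_{i=1}^ra_i\otimes b_i\otimes c_i$ with $r=\rank\tau$, and set $\mu=\sum_{i=1}^rx_i\wedge y_i\wedge z_i$ on $\FF^r\oplus\FF^r\oplus\FF^r$. Mapping the three arguments of $\tau$ into the three summands by $(a_i)$, $(b_i)$ and $(c_i)$ exhibits $\tau$ as a restriction of $\mu$. Since $\kappa^*(\mu)\le9r$, the assertion follows from Theorem \ref{upper}.
\end{proof}

\begin{para}\label{omega}
Let $\tau_n$ denote the form $\tr(ABD)$ on $n\times n$ matrices. The exponent $\omega\ge2$ of matrix multiplication over $\FF$ is the infimum of the numbers $w$ such that $\rank\tau_n/n^w$ is bounded. We need two standard consequences of block recursion \cite[Chapter 15]{bcs}. First, $\rank\tau_n\ge n^\omega$ for every $n$. Second, for every $w>\omega$ there are decompositions $\tau_n=\sum_ia_i\otimes b_i\otimes c_i$ with $O_{w,\FF}(n^w)$ terms, such that all the forms $a_i$, $b_i$ and $c_i$ occur in a list, as in \ref{programs}, that uses $O_{w,\FF}(n^w)$ coefficients.
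\end{para}

\begin{theorem}\label{cartan}
The Cartan forms $\gamma_n(A,B,D)=\tr(ABD)-\tr(ADB)$ satisfy
$$\lim_{n\to\infty}\frac{\log V(\gamma_n)}{\log n}=\lim_{n\to\infty}\frac{\log\Vst(\gamma_n)}{\log n}=\omega.$$
\end{theorem}

\begin{proof}
The form $\gamma_n$ is alternating, and is therefore admissible over every $\FF$. Set $m=\lfloor n/3\rfloor$. If $A$, $B$ and $D$ are supported in $m\times m$ blocks in the positions $(1,2)$, $(2,3)$ and $(3,1)$ respectively, then $AD=0$. Hence $\tau_m$ is a restriction of $\gamma_n$, and Proposition \ref{tensor rank} gives $m^\omega=O(\Vst(\gamma_n))$.

For the upper bound, write $n=n_1+n_2$ with $|n_1-n_2|\le1$, and divide matrices into blocks $A^{ij}$ accordingly. Set $\tau^{ijk}(A,B,D)=\tr(A^{ij}B^{jk}D^{ki})$, so that $\tau_n$ is the sum of the eight forms $\tau^{ijk}$. A cyclic permutation of the arguments of $\tau^{ijk}$ permutes its indices cyclically. The six non-constant triples of indices form two cyclic orbits, and therefore
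$$\gamma_n=\gamma_{n_1}+\gamma_{n_2}+\Alt\tau^{112}+\Alt\tau^{122},$$
where $\gamma_{n_1}$ and $\gamma_{n_2}$ are evaluated on the diagonal blocks.

Let $w>\omega$. The forms $\tau^{112}$ and $\tau^{122}$ are obtained from $\tau_n$ by setting entries equal to $0$. By \ref{omega}, the last two terms are therefore sums of $O_{w,\FF}(n^w)$ elementary forms, in linear forms that are computed from the matrix entries with $O_{w,\FF}(n^w)$ coefficients. Apply the same procedure to $\gamma_{n_1}$ and $\gamma_{n_2}$, and continue until $\gamma_1=0$ is reached. Since $w>1$, the costs of the successive stages are bounded by a convergent geometric series. Hence \ref{programs} gives $\kappa^*(\gamma_n)=O_{w,\FF}(n^w)$, and Theorem \ref{upper} gives $V(\gamma_n)=O_{w,\FF}(n^w\log n)$. As $w>\omega$ was arbitrary and $\Vst\le V$, the theorem follows.
\end{proof}

\end{document}
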